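\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
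\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title[A global Darboux theorem on Calabi--Yau fourfolds]{A global Darboux theorem for sheaves on Calabi--Yau fourfolds -- Moduli spaces in Morse--Bott form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every moduli space of Gieseker stable sheaves on a smooth projective Calabi--Yau fourfold has one global algebraic chart. There are a smooth quasi-projective variety $W$, a Morse--Bott regular function $q$ on $W$ and a smooth subvariety $U\subseteq q^{-1}(0)$ such that the moduli space is $U\cap\Crit(q)$. Its derived structure, its $(-2)$-shifted symplectic form and its virtual cycle are the ones determined by $(W,q,U)$. A projective $(-2)$-shifted symplectic derived scheme has such a chart exactly when it has an isotropic polarization. For moduli of sheaves we construct this polarization from a non-commutative twistor deformation of the fourfold.

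\smallskip
\noindent{\bf MSC codes:} 14A30, 14D20, 14J32, 14J35, 14N35, 53D30

\noindent{\bf Keywords:} Calabi--Yau fourfolds, shifted symplectic structures, Darboux theorem, Morse--Bott functions, virtual cycles
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The question}
Let $Y$ be a smooth connected projective fourfold over $\C$ with a nowhere vanishing holomorphic $4$-form $\Omega$. Fix an ample line bundle $\cO(1)$ and a polynomial $h$, and let $M$ be the moduli scheme of Gieseker stable sheaves with Hilbert polynomial $h$. It is the classical truncation of a derived scheme $\mathbf M$ with a $(-2)$-shifted symplectic form (\cite{PTVV}, \cite{BD}, \cite{PY}). Donaldson--Thomas theory of $Y$ is built on this structure.

Locally the structure is elementary. By the Darboux theorem of \cite{BBJ} and \cite{BG}, \'etale locally $\mathbf M$ is determined by a smooth variety $U$, an orthogonal bundle $E$ on $U$ and an isotropic section $s$ of $E$. The classical scheme is $s^{-1}(0)$ and the tangent complex is $T_U\to E\to\Omega_U$. In \cite{Park} this description is made coordinate-free and extended, still locally, to stacks and to families.

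There have been two ways of passing from these charts to global objects. In \cite{OT} one keeps only their infinitesimal trace, an isotropic cone in an orthogonal bundle on $M$. In \cite{BJ}, \cite{BKSY}, \cite{BSY} one glues with partitions of unity. This gives derived manifolds and global shifted potentials, at the price of leaving algebraic geometry. Derived $Quot$-schemes, which were represented by dg manifolds in \cite{BKS} with this problem in view, do supply a global algebraic ambient space. However, that ambient space is unrelated to the symplectic form.

\smallskip

So we ask: \emph{can $\mathbf M$, together with its symplectic form, be obtained from a single algebraic chart made of smooth varieties?}

\subsection{The answer}
It can, if the fibres of $E$ are allowed to be curved. To see what this means, let us rewrite the local model. Let $W$ be the total space of $E$, let $q\colon W\to\C$ be the quadratic form, and embed $U$ in $W$ as the graph of $s$. The critical scheme of $q$ is the zero section, so it is smooth. Isotropy of $s$ says that $q|_U=0$, and $s^{-1}(0)=U\cap\Crit(q)$. None of these statements mentions the linear structure of $W$.

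Accordingly, a {\bf Morse--Bott triple} $(W,q,U)$ consists of a smooth quasi-projective variety $W$, a regular function $q$ whose critical scheme $V$ is smooth and contained in $q^{-1}(0)$, and a smooth closed subvariety $U\subseteq W$ with $q|_U=0$. Such a triple defines a $(-2)$-shifted symplectic derived scheme $X(W,q,U)$ with truncation $U\cap V$ (Section \ref{MB}). The role of $E$ is played by the normal bundle of $V$, equipped with the Hessian of $q$.

\begin{main}
For any $Y$, $\cO(1)$ and $h$ there are a Morse--Bott triple $(W,q,U)$ and an equivalence of $(-2)$-shifted symplectic derived schemes
\[\mathbf M\simeq X(W,q,U).\]
One can take $U$ to be open in a projective space, and to be the whole projective space if there are no strictly semistable sheaves.
\end{main}

There is no restriction on the rank or the dimension of the sheaves, nor on the Hodge numbers of $Y$. The equality of schemes $M=U\cap V$ alone would say little. The content is that the derived structure and the form are recovered too. In particular the virtual cycle of \cite{OT} is computed by the normal cone of an intersection of two smooth varieties (Corollary \ref{Virtual}). We do not claim that $W$ can be chosen to be a vector bundle.

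\smallskip

Here is the idea of the proof. In a Darboux chart the functions on $U$ Poisson-commute. If $U$ is a projective space, one should therefore expect the hyperplane bundle to commute with itself. We make this precise by the notion of an \emph{isotropic polarization}, and we show that for projective derived schemes it is the only obstruction to a Morse--Bott chart (Theorem \ref{Criterion}).

For the determinant line bundle of a class $A\in K(Y)$, we prove isotropy when $\chi(A,A)=0$. On a K3 surface such a line bundle is never ample, because ample classes have positive Beauville--Bogomolov square. On a fourfold Simpson's ample classes do not have square zero either. However, by restricting sheaves to surfaces we find that the ample cone crosses the quadric $\chi(A,A)=0$.

Given such an $A$, we deform $\Perf(Y)$ over $\C[u]$, $\deg u=-2$, so that the period of the Calabi--Yau structure is exactly $\Omega+u\ch(A)$. The resulting deformation of the moduli stack is the isotropic polarization. It is a shifted analogue of the twistor deformation attached to a line bundle (\cite{Kal} \S4.2), and more particularly of the degenerate twistor deformations of \cite{Ver}.

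\subsection*{Contents of the paper}
In Section \ref{Two} we recall symplectic pushforwards, define $X(W,q,U)$ and compute the deformations of a symplectic fibration. In Section \ref{Three} we choose the class $A$, deform the category, and deform the moduli stack. In Section \ref{Four} we present the whole rigidified stack of semistable sheaves as a Lagrangian intersection in $T^*[-1]\PP^n$, and then build $W$ and $q$.

\subsection*{Terminology and notation}
\begin{itemize}
\item Degrees are cohomological, except for the subscripts in $HH_*$, $HC^-_*$, $\pi_*$ and $\tau_{\leq *}$. We suppress universal signs and non-zero constants in standard identifications.
\item Stacks are derived Artin stacks, almost of finite presentation over $\C$, and $t_0$ is the classical truncation. A {\bf fibration} is a morphism with perfect relative cotangent complex. Tensor products, direct images and fibre products are derived; $\cap$ is the classical intersection.
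\item For $\pi\colon Z\to B$ we write $\mathcal{DR}(Z/B)$ for the Hodge-completed de Rham complex. It is an $\cO_B$-algebra with a filtration $F^\bullet$ whose graded pieces are $\pi_*\Lambda^p\LL_{Z/B}[-p]$. Its complex of global sections is $\DR(Z/B)$.
\item The absolute complex $\DR(Z)$ depends only on $t_0Z$ and computes singular cohomology (\cite{Goo}, \cite{Bha}).
\item A section of a complex is a point of $\Omega^\infty R\Gamma$.
\end{itemize}

\section{Working with symplectic fibrations}\label{Two}

\subsection{Pushing forward}\label{Push}
We follow \cite{Park}, specializing to the shift $-2$. For a fibration $\pi\colon Z\to B$ put
\[\cI^p(Z/B):=\fib\left(\cO_B\longrightarrow\mathcal{DR}(Z/B)/F^p\right),\qquad p=1,2.\]
There are a natural map $\cI^2\to F^2\mathcal{DR}$ and a fibre sequence
\[\cI^2\longrightarrow\cI^1\longrightarrow\pi_*\LL_{Z/B}[-1].\]
For quasi-compact, quasi-separated $1$-stacks with affine stabilizers, $\cI^1$ and $\cI^2$ commute with base change, because $\pi_*$ does. For a regular embedding of classical schemes with ideal $I$ we have $\cI^p=I^p$, and the map from $\cI^2$ to $2$-forms is the projection $I^2\to\Sym^2(I/I^2)$ (\cite{Bha} \S4).

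A section of $\cI^2(Z/B)$ is a {\bf locked form}. It has an underlying closed $2$-form of degree $-2$, and we call it symplectic if this $2$-form is non-degenerate. Its image in $\cO_B$ is its {\bf potential}. An {\bf exact form} is a locked form with a null-homotopy of the potential. Equivalently, it is a function $\eta$ of degree $-1$ on $Z$ with a null-homotopy of $d_{Z/B}\eta$.

Let $B\to B'$ be another fibration. The null-homotopy exhibits $d_{Z/B'}\eta$ as the image of a section $\mu$ of $\LL_{B/B'}[-1]|_Z$, {\bf the moment map}. We use the following results (\cite{Park} Theorem A, Corollary A).
\begin{enumerate}
\item[(P1)] Passing to $\mu$ identifies exact symplectic fibrations over $B$ with exact Lagrangians in $T^*[-1](B/B')$. These are the Lagrangians whose isotropic structure is given by a function $\eta$ and a homotopy from $d\eta$ to the Liouville form.
\item[(P2)] The zero locus of $\mu$, with the restriction of $\eta$, is an exact symplectic fibration over $B'$, called {\bf the pushforward}. It is the Lagrangian intersection of $\mu$ with the zero section. Pushforwards are compatible with composition.
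\end{enumerate}
Over a point exactness is automatic:
\begin{enumerate}
\item[(P3)] A closed $2$-form of degree $-2$ on $Z$, or an isotropic structure on a morphism $Z\to T^*[-1]B$, is exact in a unique way.
\end{enumerate}
Indeed, by the fibre sequence $\DR\to\DR/F^2\to F^2\DR[1]$ the obstruction is a class in $H^0\DR(Z)$ with zero image in $H^0(\cO_Z)$. It is a locally constant function, hence zero. Uniqueness holds since $H^{<0}\DR(Z)=0$.

\subsection{Intersecting with a critical locus}\label{MB}
Let $(W,q,U)$ be a Morse--Bott triple and let $I$ be the ideal of $V=\Crit(q)$. Then $q\in I^2$. The derivatives of $q$ generate $I$, so the Hessian is a non-degenerate quadratic form on $E:=N_{V/W}$. Put $N:=U\times_WV$. By base change
\[\LL_{N/U}=E^\vee[1]|_N,\qquad \cI^2(N/U)=I^2\otimes_{\cO_W}\cO_U.\]
Thus $q$ defines a locked symplectic form on $N\to U$. Its potential is $q|_U=0$, so it is exact. We define $X(W,q,U)$ to be the pushforward of $N\to U$ to a point. The moment map has degree $-1$, hence $t_0X(W,q,U)=U\cap V$. For the triple coming from $(U,E,s)$ this is the symplectic zero locus of \cite{Park} Example B, i.e.\ the usual Darboux chart.

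\subsection{Deforming a fibration}
The next statement says that deformations are governed by Hamiltonians. For smooth symplectic varieties the corresponding idea is in \cite{KV}.

\begin{proposition}\label{Deform}
Let $\pi\colon Z\to B$ be a locked symplectic fibration of quasi-compact, quasi-separated $1$-stacks with affine stabilizers, with $2$-form $\omega$. Let $J$ be a connective quasi-coherent complex on $B$.
\begin{enumerate}
\item Extensions of $Z$ and its locked form to the trivial square-zero extension $B[J]$ correspond to sections $g$ of $\cI^1(Z/B)\otimes J$. The image of $g$ in $J$ is the variation of the potential. Its image in $\pi_*\LL_{Z/B}\otimes J[-1]$ is $\iota_v\omega$, where $v$ is the Kodaira--Spencer class.
\item If the form is exact, its exact extensions correspond to sections of $\pi^*J[-1]$. The section is the moment map, evaluated on the canonical derivation $\cO_B\oplus J\to J$.
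\item For an arbitrary square-zero extension of $B$ by $J$, the obstruction to extending lies in $H^1(B,\cI^1\otimes J)$ in the locked case, and in $H^0(Z,\pi^*J)$ in the exact case.
\end{enumerate}
\end{proposition}
\begin{proof}
Extensions $Z'$ of the stack $Z$ to $B[J]$ correspond to sections $v$ of $\TT_{Z/B}\otimes\pi^*J[1]$ (see \cite{Pri} for Artin stacks). The Gauss--Manin connection along the canonical derivation is a map
\[\nabla\colon\mathcal{DR}(Z'/B[J])/F^{p}\longrightarrow\left(\mathcal{DR}(Z/B)/F^{p-1}\right)\otimes J.\]
On the ideal $(\mathcal{DR}/F^p)\otimes J$ and on $\cO_B\oplus J$ it is the evident projection. On graded pieces it is contraction with $v$. (In a dg model the differential is perturbed by the Lie derivative along $v$, and $\nabla(\alpha,\beta)=\beta+\iota_v\alpha$ is a chain map by Cartan's formula.) Hence we have a commutative square, natural in $v$:
\[\xymatrix{\cI^2(Z'/B[J])\ar[r]^-{\nabla}\ar[d] & \cI^1(Z/B)\otimes J\ar[d]\\
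\cI^2(Z/B)\ar[r]^-{\iota_v} & \pi_*\LL_{Z/B}\otimes J[-1].}\]
Both vertical fibres are $\cI^2(Z/B)\otimes J$, and $\nabla$ induces the identity between them. So the square is cartesian.

It follows that an extension of $Z$ with its form consists of $v$, a section $g$ of $\cI^1\otimes J$, and a homotopy between $\iota_v\omega$ and the image of $g$. Since $v\mapsto\iota_v\omega$ is an equivalence, only $g$ remains. Non-degeneracy is checked at closed points, so it persists. This proves (1).

An exact extension is one with a null-homotopy of the image of $g$ in $J$, i.e.\ with a lift of $g$ to $\fib(\cI^1\otimes J\to J)=\pi_*\pi^*J[-1]$. This lift is $\nabla\eta$, which is the moment map by definition. This proves (2).

A square-zero extension is the pushout of two maps $B[J[1]]\to B$. Stacks over it, and sections of $\cO$ and $\LL$ on them, are obtained by the corresponding gluing. So an extension exists if the two pullbacks of $(Z,\text{form})$ are equivalent as deformations over $B[J[1]]$. Now (3) follows from (1) and (2) applied to $J[1]$.
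\end{proof}

\section{Constructing an isotropic polarization}\label{Three}

Let $\fX$ be a $(-2)$-shifted symplectic stack. Suppose that $t_0\fX$ is of finite type, has affine diagonal and has a projective good moduli space $\oM$ (\cite{Alp}). An {\bf isotropic polarization} of $\fX$ is an exact symplectic fibration $Z\to B\Gm$ with the following two properties:
\begin{itemize}
\item its pushforward to a point is $\fX$;
\item if $\cL$ is the corresponding line bundle on $Z$, then a positive power of $\cL|_{t_0Z}$ is the pullback of an ample line bundle on $\oM$.
\end{itemize}
The moment map is a function of degree $-2$, so $t_0Z=t_0\fX$ and the second condition makes sense.

\smallskip

In this section $\fM$ is the derived stack of semistable sheaves on $Y$ with Hilbert polynomial $h$, and $\oM\supseteq M$ is Simpson's projective moduli space. We use the symplectic form $\omega$ on $\fM$ as constructed in \cite{BD} from $\Omega\in HC^-_4(\Perf Y)$.

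The group $B\Gm$ acts on $\fM$ by tensoring with line bundles on the base. Pullback along the gerbe $\fM\to\fM/B\Gm$ is fully faithful on quasi-coherent complexes. Hence exact forms on $\fM$ are the same as exact forms on $\fM/B\Gm\to B^2\Gm$. Let $\fX$ be the pushforward of the latter to a point. This Hamiltonian reduction is the symplectic rigidification of \cite{PY}. Its truncation is $t_0\fM/B\Gm$, and its open part over $M$ is $\mathbf M$.

\subsection{Choosing a class}
We may assume that $\cO(1)$ is very ample, with first Chern class $H$. Let $\Lambda\subseteq K(Y)_\Q$ be the span of the classes $[\cO(m)]$. The Chern character identifies it with $\Q[H]/(H^5)$. It carries the symmetric form $\chi(a,b)=\chi(a^\vee\otimes b)$.

For $a\in\Lambda$ and $F\in\fM$ the number $\chi(a\otimes F)$ depends only on $a$ and $h$. Let $\Lambda_0\subset\Lambda$ be the hyperplane where it vanishes. For $a\in\Lambda_0$ the determinant
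\[\lambda(a):=\det R\Gamma(Y,a\otimes F)\]
descends to a $\Q$-line bundle on $\oM$ (\cite{HL} Thm.\ 8.1.5). Put
\[a_{m,l}(h):=\frac{[\cO(l)]}{h(l)}-\frac{[\cO(m)]}{h(m)}\in\Lambda_0.\]
Simpson's construction (\cite{Sim}, \cite{HL} \S4.3--4.4) gives the following for $m\gg0$ and $l\gg m$.
\begin{enumerate}
\item[(S)] The class $\lambda(a_{m,l}(h))$ is ample on $\oM$. For each semistable $F$, some positive multiple of it has a section on the stack of all $m$-regular sheaves with Hilbert polynomial $h$ that does not vanish at $F$.
\end{enumerate}
We also need Pavel's restriction theorems. A pure sheaf is $\ell$-semistable if it is semistable with respect to the first $\ell+1$ coefficients of the reduced Hilbert polynomial.
\begin{enumerate}
\item[(R)] Let $F$ be an $\ell$-semistable sheaf of dimension $>\ell$ on a smooth projective variety. Suppose that $F$ is torsion-free (\cite{Pav1} Thm.\ 1.1), or that $\ell=1$ (\cite{Pav2} \S3). Then the restriction of $F$ to a general divisor of large degree is $\ell$-semistable.
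\end{enumerate}
After a finite cover, every curve in $\oM$ comes from a family of semistable sheaves over a smooth projective curve, by Langton's theorem (\cite{HL} Thm.\ 2.B.1). So nefness can be tested on such families.

\begin{proposition}\label{Class}
There is an integral combination $A\in\Lambda_0$ of the $[\cO(m)]$ such that $\chi(A,A)=0$ and $\lambda(A)$ is ample on $\oM$.
\end{proposition}
\begin{proof}
It is enough to find a rational $A$. Let $d=\deg h$ and $a=a_{m,l}(h)$. If $\chi(c,c)=0$ and $\chi(x,c)\neq0$, then
\begin{equation}\label{Project}
x-\frac{\chi(x,x)}{2\chi(x,c)}\,c
\end{equation}
is isotropic.

\smallskip

\emph{The case $d\leq2$.} Let $c$ be the structure sheaf of a linear section of $Y$, of dimension $0$ if $d=1,2$ and of dimension $1$ if $d=0$. Then $c\in\Lambda_0$, $\chi(c,c)=0$ and $\chi(a,c)\neq0$. A general such linear section misses the supports of all sheaves in a given one-parameter family. Hence $\lambda(c)$ is numerically trivial, and (\ref{Project}) with $x=a$ is the required class.

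\smallskip

\emph{The case $d=3,4$.} We have
\[\chi(a,a)=\chi(\cO_Y)\left(\frac1{h(l)^2}+\frac1{h(m)^2}\right)-\frac{2\chi(\cO(l-m))}{h(l)h(m)}.\]
As $l\to\infty$ this tends to $-\infty$ if $d=3$. If $d=4$ and the rank is $r$, it tends to $\chi(\cO_Y)/h(m)^2-2/(rh(m))$. So $\chi(a,a)<0$ for $l\gg m\gg0$.

Put $c:=\lim_l a_{m,l}/l$ if $d=3$, and $c:=\lim_m\lim_l m\,a_{m,l}$ if $d=4$. Expanding $e^{mH}/h(m)$ shows that the limit exists, is rational and non-zero, and has Chern character divisible by $H^3$. Thus $\chi(c,c)=0$. As a limit of ample classes, $\lambda(c)$ is nef. The function $\varphi(k)=\chi(\cO(k),c)$ is a non-zero polynomial of degree $\leq1$. Therefore
\[\chi(a,c)=\varphi(l)/h(l)-\varphi(m)/h(m)\neq0\qquad\text{for }l\gg m\gg0.\]

\begin{lemma}
There is $b\in\Lambda_0$ with $\ch(b)\equiv-H^2 \bmod H^3$ such that $\lambda(b)$ is nef.
\end{lemma}
\begin{proof}
For $k=(k_1,k_2)$ consider the following conditions on a sheaf $F\in\fM$ and sections $f_i\in H^0(\cO(k_i))$: the sequence $f_1,f_2$ is $F$-regular, $F/f_1F$ is pure, and $F/(f_1,f_2)F$ is Gieseker semistable. They are open conditions. So the sheaves that admit such $f_1,f_2$ form an open substack $\fM_k$. Applying (R) twice with $\ell=d-2$, we see that the $\fM_k$ cover $\fM$. Choose a finite subcover.

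Let $h_k$ be the Hilbert polynomial of the quotients. It has degree $d-2\geq1$. Choose $l'\gg m'\gg0$ so that (S) holds for $h_k$, and so that $F/(f_1,f_2)F$ is $m'$-regular for all $F\in\fM$ and all $F$-regular sequences of degrees $k$. The latter is possible by the Koszul resolution. Put
\[b_k:=(1-[\cO(-k_1)])\,(1-[\cO(-k_2)])\;a_{m',l'}(h_k)\in\Lambda_0.\]
Its Chern character starts with a negative multiple of $H^2$.

Consider a family over a smooth projective curve $C$ that meets $\fM_k$. A general $f_1$ is regular on every member, since containing a given positive-dimensional subvariety imposes at least two conditions on $f_1$. The quotient is pure for one member, hence for all but finitely many. The same count then shows that a general $f_2$ is regular on all the quotients. We obtain a flat family of $m'$-regular sheaves over $C$, one of which is semistable. By (S), a positive multiple of $\lambda(b_k)|_C$ has a non-zero section. So $\deg\lambda(b_k)|_C\geq0$.

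Rescale the $b_k$ so that the coefficient of $H^2$ is $-1$. The classes in $\Lambda_0$ with Chern character divisible by $H^3$ form the line $\Q c$, so the $b_k$ now differ by multiples of $c$. Let $b$ be the one with $b-b_k\in\Q_{\geq0}\,c$ for all $k$. Since $\lambda(c)$ is nef, so is $\lambda(b)$.
\end{proof}

We have $\chi(b,b)=H^4>0$ and $\chi(b,c)=0$. Since $\chi(a,a)<0$, the real class $x=(1-s)a+sb$ is isotropic for some $0<s<1$. Moreover $\lambda(x)$ is ample and $\chi(x,c)\neq0$. Applying (\ref{Project}) to a rational class close to $x$ gives a rational isotropic class close to $x$. Ampleness is an open condition, so we are done.
\end{proof}

We fix such a class $A$.

\subsection{Deforming the category}
Write $HH^*$, $HH_*$, $HC^-_*$ for the Hochschild and negative cyclic groups of $\Perf(Y)$, and let $t\in HC^-_{-2}(\C)$ be the periodicity element. We use the following standard facts.
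\begin{enumerate}
\item[(H1)] $HH_i=\bigoplus_{p-p'=i}H^{p'}(\Omega^p_Y)$. It vanishes for $|i|>4$, and $HH_4=HC^-_4=\C\,\Omega$. Cap product with $\Omega$ is an isomorphism $HH^i\to HH_{4-i}$.
\item[(H2)] By Hodge degeneration, $t$ is injective on $HC^-_*$ with cokernel $HH_*$, and the Connes operator $\mathsf B$ vanishes on $HH_*$. Since $\iota_{[x,y]}=\pm[[\mathsf B,\iota_x],\iota_y]$ (\cite{TT}), the Gerstenhaber bracket on $HH^*$ is zero.
\item[(H3)] The Mukai pairing $HH_i\otimes HH_{-i}\to\C$ is perfect, gives $\chi$ on Chern characters, and satisfies $\langle x\cap y,y'\rangle=\pm\langle y,x\cap y'\rangle$ (\cite{Shk}, \cite{She}).
\end{enumerate}
Define $\kappa\in HH^4$ by $\kappa\cap\Omega=\ch(A)$. Then $\langle\Omega,\kappa\cap\ch(A)\rangle=\pm\chi(A,A)=0$. Hence
\begin{equation}\label{Null}
\kappa\cap\ch(A)=0\in HH_{-4}.
\end{equation}

Choose a basis $\{\theta_i\}$ of $HH^6$ and a generator $\theta'$ of $HH^8$. Let $R':=\C[u,v_i,w]$, with $u,v_i,w$ of degrees $-2,-4,-6$ and zero differential. We also denote these variables by $z_1,\dots,z_s$, and the ideal they generate by $\fm$.

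\begin{lemma}\label{Family}
There is a dg $R'$-algebra $\cA'$ with $\Perf(\cA'\otimes_{R'}\C)\simeq\Perf(Y)$, whose Kodaira--Spencer classes at the origin along $u,v_i,w$ are $\kappa,\theta_i,\theta'$.
\end{lemma}
\begin{proof}
Let $G$ be a split generator of $\Perf(Y)$, and let $\cA_0$ be a strictly unital minimal ${\rm A}_\infty$-model of $R{\rm End}(G)$. It is finite dimensional. We complete $u\kappa+\sum v_i\theta_i+w\theta'$ to a Maurer--Cartan element in the normalized Hochschild cochains of $\cA_0$ with coefficients in $\fm$. For coefficients of degree $-2j$ the obstruction lies in $HH^{2j+3}$. For $j=2$ it is $\frac12[\kappa,\kappa]=0$, and for $j\geq3$ the group is zero. We obtain a curved ${\rm A}_\infty$-structure on $\cA_0\otimes R'$.

We remove the curvature by changing the generator, an idea taken from \cite{LV} and \cite{BKP}. Let $K=R'[\varepsilon_1,\dots,\varepsilon_s]$ be the Koszul algebra, with $\varepsilon_k\mapsto z_k$. Its augmentation ideal $K^+$ is graded by polynomial degree, with acyclic pieces. So the curved Maurer--Cartan equation has a solution $\tau\in\cA_0\otimes K^+$, found one polynomial degree at a time. Let $K$ act on itself, and twist $\cA_0\otimes{\rm End}_{R'}(K)$ by $\tau$. All sums involved are finite for degree reasons. The result is an ${\rm A}_\infty$-algebra over $R'$ without curvature. Let $\cA'$ be a dg model of it.

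Its reduction modulo $\fm$ is the endomorphism algebra of the twisted complex $G'=(G\otimes\C[\varepsilon_1,\dots,\varepsilon_s],\tau)$. Adjoining the $\varepsilon_k$ one at a time, we see that $G'$ is obtained from $G$ by repeatedly taking the cone of an endomorphism of positive degree. In $\Perf(Y)$ such endomorphisms are nilpotent, so each cone generates the same thick subcategory. Thus $G'$ is a split generator.

Finally, $G$ and $G'$ are two objects of one curved ${\rm A}_\infty$-category over $R'$. Its Kodaira--Spencer classes restrict to those of the two endomorphism algebras, which therefore agree under Morita equivalence.
\end{proof}

We need the Gauss--Manin connection (\cite{Get}, \cite{PVV}) in a form that is visibly functorial. Let $\mathcal C$ be an $R'$-linear dg category. The absolute Hochschild complex $HH(\mathcal C)$ is an $S^1$-equivariant module over $HH(R')=\bigoplus\Omega^p_{R'}[p]$ (\cite{TV}), and $HH(\mathcal C/R')=HH(\mathcal C)\otimes_{HH(R')}R'$. Tensor $HH(\mathcal C)$ with the square-zero extension $R'\oplus\Omega^1_{R'}[1]$ of $R'$. The components of the boundary map are operators
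\[D_k\colon HC^-_n(\mathcal C/R')\longrightarrow HC^-_{n-2+\deg z_k}(\mathcal C/R'),\qquad D_k(fx)=fD_kx+t\frac{\partial f}{\partial z_k}x.\]
They are natural for $R'$-linear functors, and they obey the chain rule under base change. After forgetting the circle action, the boundary map is induced by the extension of the diagonal bimodule that defines the Kodaira--Spencer class. So modulo $t$ the operator $D_k$ is the cap product with that class.

From now on these complexes are completed $\fm$-adically. The completion can be written as $\lim_n(-\otimes_{HH(R')}\tau_{\leq n}HH(R'))$, so it respects all the above structure. It does not change connective complexes.

\begin{lemma}\label{Free}
$HC^-_*(\cA'/R')$ is a finite free module over the graded power series ring $Q=R'[[t]]$, and its reduction modulo $\fm$ is $HC^-_*$.
\end{lemma}
\begin{proof}
By homological perturbation, the completed negative cyclic complex is quasi-isomorphic to $(HH_*\otimes Q,\delta)$ with $\delta\equiv0$ modulo $(t,\fm)$. By (H2) we have $\delta\equiv0$ modulo $\fm$. Now $Q[t^{-1}]=\C[[\zeta]][t^{\pm1}]$, where $\zeta=(tu,t^2v_i,t^3w)$. After inverting $t$, each homology group is a finitely generated $\C[[\zeta]]$-module with a connection, hence is free. Therefore taking homology commutes with setting $\zeta=0$, and the homology has the same rank as the complex. This forces $\delta=0$.
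\end{proof}

Let $R:=\C[u]$. Numbers $\alpha_i,\beta\in\C$ define a map $R'\to R$ by $v_i\mapsto\alpha_iu^2$, $w\mapsto\beta u^3$. Let $\cA:=\cA'\otimes_{R'}R$, and let $D$ be the Gauss--Manin operator on $HC^-_*(\cA/R)$. We choose the curve so that the period is linear in $u$. This is an instance of Barannikov's flat coordinates \cite{Bar}.

\begin{proposition}\label{Period}
For suitable $\alpha_i,\beta$ there are $\Omega_R\in HC^-_4(\cA/R)$ and $\Gamma\in HC^-_0(\cA/R)$, restricting at $u=0$ to $\Omega$ and $\ch(A)$, such that
\[D\Omega_R=\Gamma,\qquad D\Gamma=0.\]
\end{proposition}
\begin{proof}
Fix a basis of the free module in Lemma \ref{Free}. In the induced basis $D=t\partial_u+\sum_{i\geq0}u^iC_i$, where the $C_i$ are $\C[t]$-linear operators on $HC^-_*$. The chain rule gives the following.
\begin{itemize}
\item $C_0$ does not depend on $\alpha,\beta$, and is $\kappa\,\cap$ modulo $t$.
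\item $C_1$ does not depend on $\beta$. Modulo $t$ it is a fixed operator plus $2\sum\alpha_i\theta_i\,\cap$.
\item Modulo $t$, $C_2$ is an operator depending only on $\alpha$, plus $3\beta\theta'\,\cap$.
\end{itemize}
Write $\Gamma=\sum u^j\Gamma_j$ and $\Omega_R=\sum u^j\Omega_j$, with $\Gamma_0=\ch(A)$ and $\Omega_0=\Omega$. For $j\geq1$ we have to solve
\[jt\,\Gamma_j=-\sum_{i<j}C_i\Gamma_{j-1-i},\qquad jt\,\Omega_j=\Gamma_{j-1}-\sum_{i<j}C_i\Omega_{j-1-i}.\]
By (H2) each equation has a unique solution, provided that its right hand side maps to zero in $HH_*$.

For the first equation this image lies in $HH_{-2-2j}$. It vanishes by (\ref{Null}) if $j=1$, and by (H1) if $j\geq2$. So $\Gamma$ exists for all $\alpha,\beta$. Note that $\Gamma_1$ is independent of $\alpha,\beta$, and $\Gamma_2$ is independent of $\beta$.

For the second equation the image lies in $HH_{2-2j}$. For $j=1$ it is $\ch(A)-\kappa\cap\Omega=0$. For $j=2$ it is a fixed class minus $2\sum\alpha_i\theta_i\cap\Omega$, and by (H1) we can choose $\alpha$ to make it vanish. For $j=3$ it is then a fixed class minus $3\beta\theta'\cap\Omega$, and we choose $\beta$ to make it vanish. For $j\geq4$ the group is zero.
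\end{proof}

\subsection{Deforming the moduli stack}
We identify a family $F$ over $\Spec S$ with the functor $R\Gamma(Y,-\otimes F)\colon\Perf(Y)\to\Perf(S)$, as in \cite{ToVa}. For a connective $R$-algebra $S$, let $\fN(S)$ be the space of exact $R$-linear functors $\Perf(\cA)\to\Perf(S)$ whose base change to $\pi_0S$ belongs to $\fM$. The fibre of $\fN\to\Spec R$ over $u=0$ is $\fM$, and $t_0\fN=t_0\fM$.

Let us check that $\fN\to\Spec R$ is a fibration of Artin stacks. The functor $\fN$ is nilcomplete and infinitesimally cartesian, because $\Perf$ is. An $S$-point is a module $P$ over $\cA_S=\cA\otimes_RS$ that is perfect over $S$. Its deformations over $S\oplus J$ form the space ${\rm Map}_S(L,J)$, where $L=P\otimes_{\cA_S}P^\vee[-1]$. The complex $L\otimes_S\pi_0S$ is a pullback of $\LL_\fM$, so it is perfect. Hence $\lim_nL\otimes_S\tau_{\leq n}S$ is perfect, and it corepresents the same functor on connective modules $J$. It is therefore the cotangent complex, and Lurie's criterion (\cite{HAG} Thm.\ C.0.9) applies.

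\begin{theorem}\label{Polar}
The rigidified stack $\fX$ of semistable sheaves has an isotropic polarization whose line bundle restricts to $\lambda(A)$ on $t_0\fX$.
\end{theorem}
\begin{proof}
For a connective $S$, the multiplicative Hochschild--Kostant--Rosenberg theorem (\cite{TV}) naturally identifies the negative cyclic complex of $S/R$ with $\prod_pF^p\DR(S/R)[2p]$. It takes $D$ to the boundary maps $\nabla$ of the fibre sequences
\begin{equation}\label{GM}
F^{p-1}\DR(-/R)[1]\xrightarrow{\ du\wedge\ }F^p\DR(-)\longrightarrow F^p\DR(-/R).
\end{equation}
Apply the tautological functors $\Perf(\cA)\to\Perf(S)$ and take the limit over all $\Spec S\to\fN$. The components $p=2$ of $\Omega_R$ and $p=1$ of $\Gamma$ give classes
\[\omega_R\in H^0F^2\DR(\fN/R),\quad\gamma\in H^2F^1\DR(\fN/R),\qquad\nabla\omega_R=\gamma,\quad\nabla\gamma=0.\]
By the construction in \cite{BD}, $\omega_R|_\fM=\omega$. In particular $\omega_R$ is non-degenerate. By naturality of the Chern character, $\gamma|_\fM=c_1(\lambda(A))$.

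\smallskip

Since $\nabla\gamma=0$, the class $\gamma$ lifts to $\tilde\gamma\in H^2F^1\DR(\fN)$. Consider the square
\[\xymatrix{R\Gamma(\fN,\Gm)\ar[r]^-{d\log}\ar[d] & F^1\DR(\fN)[1]\ar[d]\\
R\Gamma(t_0\fN,\Gm)\ar[r]^-{d\log} & F^1\DR(t_0\fN)[1].}\]
As $\DR(\fN)=\DR(t_0\fN)$, the right vertical fibre is $R\Gamma(\fN,\tau_{\geq1}\cO)$. The map to it from the left vertical fibre is the logarithm, which is an equivalence. So the square is cartesian. Hence $\lambda(A)|_{t_0\fN}$ extends to a line bundle $\cL$ on $\fN$ with $c_1(\cL)=\tilde\gamma$.

\smallskip

We now have a morphism
\[(u,\cL)\colon\fN\longrightarrow\Sigma:=\Spec R\times B\Gm=T^*[-1]B\Gm.\]
It pulls the canonical symplectic form back to $du\wedge c_1(\cL)=du\wedge\nabla\omega_R$. By (\ref{GM}), $\omega_R$ is a null-homotopy of this form, i.e.\ an isotropic structure. It induces a morphism of fibre sequences on $\fN$:
\[\xymatrix{\TT_{\fN/\Sigma}\ar[r]\ar[d] & \TT_{\fN/R}\ar[r]\ar[d]^{\omega_R} & \TT_{B\Gm}\ar[d]\\
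\LL_\fN[-2]\ar[r] & \LL_{\fN/R}[-2]\ar[r] & \LL_R[-1].}\]
The middle and right arrows are equivalences, hence so is the left one. Thus $\fN\to\Sigma$ is Lagrangian. By (P3) and (P1), $\fN\to B\Gm$ is an exact symplectic fibration with moment map $u$. Its pushforward to a point is the fibre $\{u=0\}$ with the restriction of $\omega_R$, that is $(\fM,\omega)$.

\smallskip

It remains to rigidify. The group $B\Gm$ acts on $\fN$ over $R$. The weight of $\cL$ is $\chi(A\otimes F)=0$, so $\cL$ descends to $\fN/B\Gm$. As for $\fM$, the exact form descends to
\[\fN/B\Gm\longrightarrow B\Gm\times B^2\Gm.\]
Its pushforward to $B^2\Gm$ is $\fM/B\Gm$, so its pushforward to a point is $\fX$. Let $Z$ be its pushforward to $B\Gm$. By (P2), the pushforward of $Z$ to a point is $\fX$ as well. By Proposition \ref{Class}, $Z\to B\Gm$ is an isotropic polarization.
\end{proof}

\section{Representation by a Morse--Bott triple}\label{Four}

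In the next two subsections $\fX$ is any $(-2)$-shifted symplectic stack with a projective good moduli space $\oM$, as at the beginning of Section \ref{Three}.

We use Serre vanishing in the following form. Let $\mathcal F$ be a connective complex with coherent homotopy sheaves, on a stack whose truncation has a projective good moduli space of dimension $\delta$. Let $\cL$ be a line bundle whose restriction to the truncation comes from an ample one. Then for $m\gg0$ we have $H^{>0}(\mathcal F\otimes\cL^m)=0$, and every section of $\pi_0\mathcal F\otimes\cL^m$ lifts to $\mathcal F\otimes\cL^m$. Indeed, the direct image to the good moduli space is exact and preserves coherence, and only the sheaves $\pi_i\mathcal F$ with $i\leq\delta$ can contribute.

\subsection{Lifting to a projective space}
We deform over odd parameters, and then exchange these parameters with their momenta.

\begin{theorem}\label{Lift}
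Suppose that $\fX$ has an isotropic polarization. Then there are a closed embedding $\oM\subseteq\PP^n$ and an exact symplectic fibration $N\to\PP^n$, with truncation $t_0\fX\to\oM\to\PP^n$, whose pushforward to a point is $\fX$. In other words,
\[\fX\simeq N\times_{T^*[-1]\PP^n}\PP^n.\]
\end{theorem}
\begin{proof}
Let $Z\to B\Gm$ be the polarization. The power maps $B\Gm\to B\Gm$ have zero relative cotangent complex, so we may replace $\cL$ by a positive power. Thus we can assume that $H^i(Z,\cL^j)=0$ for all $i,j\geq1$, and that there are $s_0,\dots,s_n\in H^0(Z,\cL)$ defining a closed embedding $\oM\subseteq\PP^n$.

Denote the tautological line bundle on $B\Gm$ also by $\cL$, and consider two stacks over $B\Gm$:
\[\mathbb A:=[\Spec\C[x_0,\dots,x_n]/\Gm],\qquad\mathbb B:=[\Spec\C[p_0,\dots,p_n]/\Gm].\]
Here the $x_i$ are sections of $\cL$ of degree $0$, and the $p_i$ are sections of $\cL^{-1}$ of degree $-1$. The Postnikov tower of the exterior algebra $\cO_{\mathbb B}$ builds $\mathbb B$ from $B\Gm$ by $n+1$ square-zero extensions. Their ideals are
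\[J_j=\Lambda^j(\C^{n+1})\otimes\cL^j[j],\]
and the first extension is trivial.

By Proposition \ref{Deform}(2), the sections $s_i$ define an exact symplectic fibration over the first extension. By Proposition \ref{Deform}(3), the obstruction at step $j\geq2$ lies in $\Lambda^j(\C^{n+1})\otimes H^j(Z,\cL^j)=0$. So we obtain an exact symplectic fibration $N\to\mathbb B$ with fibre $Z$ over $p=0$. Its moment map relative to $B\Gm$ restricts to $(s_i)$ on $Z$.

By (P1), $N$ is an exact Lagrangian in
\[T^*[-1](\mathbb B/B\Gm)=\mathbb B\times_{B\Gm}\mathbb A=T^*[-1](\mathbb A/B\Gm).\]
The two Liouville forms differ by the differential of $\sum x_ip_i$. Replacing $\eta$ by $\eta-\sum x_ip_i$ and using (P1) again, we get an exact symplectic fibration $N\to\mathbb A$ with moment map $(p_i)$, up to sign. Its pushforward to $B\Gm$ is $\{p=0\}=Z$. The exact form on it is the original one, because $\sum x_ip_i$ vanishes identically on $\{p=0\}\subset\mathbb B\times_{B\Gm}\mathbb A$. By (P2), the pushforward of $N\to\mathbb A$ to a point is $\fX$.

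On $t_0N=t_0Z$ the map to $\mathbb A$ is given by the $s_i$. Hence $N$ maps to the open substack $\PP^n\subset\mathbb A$.
\end{proof}

\subsection{Building the potential}
Now we deform $N$ once more, this time as a locked fibration. The potential of the deformation will be the function $q$.

\begin{theorem}\label{Criterion}
Let $M\subseteq\oM$ be an open subscheme over which $t_0\fX\to\oM$ is an isomorphism. If $\fX$ has an isotropic polarization, then
\[\fX|_M\simeq X(W,q,U)\]
for a Morse--Bott triple with $U=\PP^n\setminus(\oM\setminus M)$.

In particular, a $(-2)$-shifted symplectic derived scheme with projective truncation comes from a Morse--Bott triple if and only if it has an isotropic polarization.
\end{theorem}
\begin{proof}
For the ``only if'' part, push $U\times_WV\to U$ forward along the map $U\to B\Gm$ given by an ample line bundle.

For the rest, take $N\to\PP:=\PP^n$ from Theorem \ref{Lift}, and put $U=\PP\setminus(\oM\setminus M)$. We have to find a triple with $N|_U\simeq U\times_WV$ as exact symplectic fibrations over $U$.

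\smallskip

\emph{A formal potential.} Since $\oM\subseteq\PP$ is closed, the complex $\cI:=\cI^1(N/\PP)$ is connective, and its homotopy sheaves are coherent. Choose $m\geq1$ such that $H^1(\PP,\cI(jm))=0$ for all $j\geq1$, and such that there are sections $g_1,\dots,g_r$ of $\cI(m)$ generating $\pi_0\cI(m)$.

Let $T$ be the total space of $\cO(-m)^{\oplus r}$, with fibre coordinates $y_1,\dots,y_r$. Let $T_j$ be the $j$-th infinitesimal neighbourhood of the zero section $\PP$. The ideal of $T_{j-1}$ in $T_j$ is a sum of copies of $\cO(jm)$, and $T_1$ is a trivial extension. By Proposition \ref{Deform}(1), the $g_i$ define a locked symplectic fibration $N_1\to T_1$ extending $N$. By Proposition \ref{Deform}(3), it extends to a compatible system of locked symplectic fibrations $N_j\to T_j$.

The ring $S=\Gamma(T,\cO)$ is a Segre--Veronese ring, and $T\to\Spec S$ is projective with fibre $\PP$ over the vertex. Let $\widehat S$ be the completion at the vertex, and put $\widehat T:=T\times_{\Spec S}\Spec\widehat S$. The potentials of the $N_j$ define an element
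\[q\in\lim\Gamma(T_j,\cO)=\widehat S,\qquad q\equiv\sum y_i\bar g_i\mod(y)^2.\]
Here the images $\bar g_i\in H^0(\cO(m))$ of the $g_i$ generate the ideal of $\oM$. By the theorem on formal functions, $dq$ is a section of the pullback of $\Omega_T$ to $\widehat T$. Let $\widehat V\subseteq\widehat T$ be its classical zero scheme. Then $\widehat V\cap\PP=\oM$.

\smallskip

\emph{The potential is Morse--Bott along $M$.} Let $\widehat\cO=\lim\cO_{T_j}|_U$. Over $U$ the map $N\to\PP$ is a closed embedding of derived schemes, so $\LL_{N/U}$ lies in degrees $\leq-1$. By self-duality $\LL_{N/U}=E^\vee[1]$ for a vector bundle $E$, say of rank $e$. Thus locally $N$ is the derived zero locus of $e$ functions.

The maps $\pi_0\cI^1(N_j/T_j)\to\pi_0\cI^1(N_{j-1}/T_{j-1})$ are surjective, so on an affine open set these equations lift step by step. By Nakayama's lemma we get $f_1,\dots,f_e\in\widehat\cO$ whose derived zero locus in $T_j$ is $N_j$, compatibly in $j$.

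The Kodaira--Spencer class of $N_1$ has the components $\partial f/\partial y_i$, which are sections of $E(m)$. By Proposition \ref{Deform}(1), the symplectic form identifies them with the images of the $g_i$ in $E^\vee(m)$. These images generate, because $\pi_0\cI\to\pi_0E^\vee$ is surjective. So the matrix $\partial f/\partial y$ has rank $e$ along $M$. Hence $f$ is part of a regular system of parameters at each closed point of $M$.

It follows that $\lim\cO_{N_j}|_U=\widehat\cO/I$, for a globally defined ideal $I$ that is locally generated by the regular sequence $f$. By base change, over $U$ we have
\begin{equation}\label{Formal}
\cO_{N_j}=(\widehat\cO/I)\otimes_{\widehat\cO}\cO_{T_j},\qquad\cI^2(N_j/T_j)=I^2\otimes_{\widehat\cO}\cO_{T_j}.
\end{equation}
The locked forms on the $N_j$ converge to a section of $I^2\subseteq\widehat\cO$. This section equals its own potential, so it is $q$. Therefore $q\in I^2$, and under (\ref{Formal}) with $j=0$ it induces the given form on $N|_U$.

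In particular the class of $q$ in $\Sym^2(I/I^2)$ is non-degenerate, so the partial derivatives of $q$ generate $I$. Thus $I$ is the completion of the ideal $I_{\widehat V}$ of $\widehat V$. By faithful flatness of completion, there is an open $\widehat W\subseteq\widehat T$ with $\widehat W\cap\PP=U$, on which $q\in I_{\widehat V}^2$ and $I_{\widehat V}$ is locally generated by $e$ elements.

\smallskip

\emph{An algebraic potential.} The map $S\to\widehat S$ is regular. By Popescu's theorem (\cite{Stacks} Tag 07GC), $\widehat S$ is a filtered colimit of smooth $S$-algebras $S_\nu$. So $\widehat T$ is the limit of the smooth quasi-projective schemes $T_\nu=T\times_{\Spec S}\Spec S_\nu$. For large $\nu$, the data $\widehat W$, $\widehat V\cap\widehat W$ and $q$ descend to an open $W\subseteq T_\nu$, a closed subscheme $V\subseteq W$ locally defined by $e$ equations, and a function $q\in I_V^2$.

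The map $U\to\widehat W\to W$ is a closed embedding, because $\PP\to T_\nu$ is a section of the projection to $\PP$. We have $q|_U=0$ and $U\cap V=M$. At a closed point of $M$, the equations of $V$ have independent differentials and the Hessian of $q$ is non-degenerate, since both statements hold after pullback to $\widehat\cO$. Hence near $M$ the scheme $V$ is smooth and coincides with $\Crit(q)$. On $U\setminus M$ we have $dq\neq0$, again by pullback. Shrinking $W$ around $U$, we obtain a Morse--Bott triple.

Finally, the equations of $V$ remain a regular sequence in $\widehat\cO$. So $\cO_V$ and $I_V^2$ pull back, in the derived sense, to $\widehat\cO/I$ and $I^2$. Now (\ref{Formal}) with $j=0$ identifies $U\times_WV$, with the form defined by $q$, with $N|_U$. The null-homotopy of the potential is unique, because $U$ is classical.
\end{proof}

Theorems \ref{Polar} and \ref{Criterion} together prove the Main Theorem.

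\subsection{Reading off the virtual cycle}
We return to moduli of sheaves. Let $(W,q,U)$ be as in the Main Theorem, and let $E=N_{V/W}|_M$.

\begin{corollary}\label{Virtual}
The self-dual complex $\TT_{\mathbf M}|_M$ is represented by
\[T_U|_M\longrightarrow E\longrightarrow\Omega_U|_M,\]
where the first map is the projection to the normal bundle of $V$ and the second is its adjoint for the Hessian. If the virtual dimension is even and an orientation is given, the virtual cycle of \cite{OT} is
\[[M]^{\rm vir}=\sqrt{0^!_E}\,\left[C_{M/U}\right],\]
where $C_{M/U}\subseteq E$ is the normal cone of $U\cap V$ in $U$.
\end{corollary}
\begin{proof}
The derived scheme $\mathbf M$ is the zero locus in $N=U\times_WV$ of a section of $\Omega_U[-1]$, and $\LL_N|_M=[E^\vee\to\Omega_U]$. Hence $\LL_{\mathbf M}|_M=[T_U\to E^\vee\to\Omega_U]$.

By (P2), the image of the symplectic form in $\Lambda^2\LL_{\mathbf M/U}[-2]$ comes from the Hessian in $\Lambda^2\LL_{N/U}[-2]$. So on $M$ the form lifts to the part of $\Lambda^2\LL_{\mathbf M}[-2]$ that lies in degrees $\geq0$. It is therefore represented by a chain map, with components in $\Sym^2E^\vee$ and $\Omega_U\otimes T_U$. The first component is the Hessian. The second comes from the canonical form of $T^*[-1]U$, and is the identity.

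The cycle of \cite{OT} is defined by applying $\sqrt{0^!_E}$ to the cone of the two-term obstruction theory $[E^\vee\to\Omega_U]\to\LL_M$. Here this is the obstruction theory of the intersection $U\times_WV$, whose cone is $C_{M/U}$.
\end{proof}

\begin{remark}
The curved fibres can be straightened in the smooth category. Choose a $C^\infty$ tubular neighbourhood of $V$ with holomorphic fibres, and apply the Morse lemma fibrewise. This identifies $q$ with the quadratic form on $N_{V/W}$. On an analytic neighbourhood of $M$ in $U$ we get a complex orthogonal bundle with a $C^\infty$ isotropic section $s$ whose zero set is $M$. With respect to a positive real form, $s=s_1+is_2$ with $|s_1|=|s_2|$ and $s_1\perp s_2$. This is the shape of the data that are glued in \cite{BJ} and \cite{BSY}, obtained here in one chart.
\end{remark}

\begin{remark}
Theorems \ref{Polar} and \ref{Lift} include the strictly semistable sheaves. Thus the whole rigidified quotient of the semistable part of the derived $Quot$-scheme is a Lagrangian intersection in $T^*[-1]\PP^n$. The Morse--Bott description is proved for the stable locus.
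\end{remark}

\end{document}
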